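\documentclass[11pt,reqno]{article}
\usepackage{amsfonts,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Rr}{\mathcal R}
\newcommand{\dl}[1]{\frac{d#1}{#1}}

\begin{document}

\title{{\sc Blow-up or Diffusive-dominated Behavior for the\\ Doubly Parabolic Keller--Segel Equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Brownian particles which attract each other through a field that they emit and that diffuses in turn, that is, the doubly parabolic Keller--Segel system, in $\R^N$ with $N\ge3$. We prove that a solution of finite mass either blows up in finite time, or decays at the rate of the heat equation and converges to the heat kernel. No smallness, symmetry or moment condition is assumed. In particular, blow-up in infinite time never occurs. We also prove, again without symmetry, that every datum with sufficiently negative free energy blows up in finite time. The main tool is a bound of the interaction energy by twice the entropy, with a remainder that is sublinear in the flux.
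\end{abstract}

\medskip
\centerline{Mathematics subject classification numbers: 35B40, 35B44, 35K40, 35Q92}

\section{Introduction}

This paper is about the aggregation-diffusion system
\begin{subequations}\label{KS}
\begin{align}
&\partial_t\rho=\Delta\rho-\nabla\cdot(\rho\nabla c),\label{KS1}\\
&\tau\,\partial_tc=\Delta c-\kappa c+\rho,\label{KS2}\\
&\rho(0,\cdot)=\rho_0,\qquad c(0,\cdot)=c_0,
\end{align}
\end{subequations}
for a density $\rho\ge0$ and a field $c\ge0$ on $\R^N$, $N\ge3$, where $\tau>0$ and $\kappa\ge0$ are arbitrary. It is the chemotaxis model of Keller and Segel \cite{KeSe}. Solving \eqref{KS2} for $c$ turns \eqref{KS1} into a mean-field equation whose pair potential is attractive, singular and retarded in time.

When the interaction is instantaneous, $c=-W*\rho$, and $W$ is regular, the competition between aggregation and diffusion is well understood. Ca\~nizo, Carrillo and Schonbek \cite{CCS} asked when diffusion dominates at large times, and obtained the decay rates and the profile of the heat equation under smallness conditions on $W$ and $\rho_0$. Carrillo, G\'omez-Castro, Yao and Zeng \cite{CGYZ} removed the smallness for bounded potentials with decaying derivatives. Karch and Soga \cite{KaSo} weakened their hypotheses and also treated singular repulsive potentials.

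For singular attraction some condition is needed, because solutions may blow up. The weakest conceivable condition is that they do not, and we ask whether it suffices. Must a solution that exists for all times behave like the heat equation, or can the two effects stay in balance forever?

For \eqref{KS}, heat-like behavior is known for data that are small in critical norms \cite{CP}, with a size restriction that relaxes for large $\tau$ in the global existence theory \cite{BBB}. Nagai, Syukuinn and Umesako \cite{NSU} obtained it, for $\tau=\kappa=1$, for solutions that are assumed to be bounded. In the other direction, \cite{HW,W10,CCE} give conditions for unboundedness or concentration, without deciding whether this happens in finite or infinite time. Winkler \cite{W13,W20} proved finite-time blow-up for \emph{radial} data of low energy, by bounding the free energy from below by a sublinear power of its dissipation; see \cite{LZ} for a recent radial criterion. We know of no such result without symmetry, nor of any result which excludes infinite-time blow-up for general data.

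We prove that the answer is yes. Every solution with integrable and bounded data satisfies exactly one of the following (Theorems \ref{th:decay} and \ref{th:heat}):
\begin{itemize}
\item it blows up in finite time;
\item it is global, $\|\rho(t)\|_\infty\le C(1+t)^{-N/2}$, and $\rho(t)$ converges to the heat kernel times its mass.
\end{itemize}
The data of the second kind form an open set, so the solutions on the threshold between the two behaviors blow up in finite time. Theorem \ref{th:blowup} gives the energy criterion for finite-time blow-up without symmetry. The dichotomy fails for $N=2$, $\kappa=0$, where there are steady states of finite mass, and it fails in higher dimensions if the mass is infinite \cite{BKP}. For the instantaneous model, infinite-time blow-up occurs in such situations \cite{BCM,NS}. An analogous classification for the supercritical semilinear heat equation is due to Souplet \cite{So}. It rests on the Giga--Kohn weighted energy, for which no analogue is known here.

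The obstacle in the non-radial case can be described heuristically. Mass can concentrate along a surface of codimension two, with a planar steady state of mass $8\pi$ as cross-section. If this filament has thickness $\varepsilon$, its interaction energy and its dissipation are both of order $\log(1/\varepsilon)$. So no sublinear bound on the interaction energy should hold, and a linear one leaves room for solutions that concentrate forever. However, entropy and interaction cancel in the free energy exactly at mass $8\pi$. We prove that no filament in approximate equilibrium is heavier than this, with a polynomial error, and sum this information over scales.

The argument borrows from geometric analysis. We use the monotonicity formula known for Liouville's equation \cite{DL}, a covering argument in the spirit of Michael and Simon \cite{MS}, cone splitting \cite{CN}, and one step of Allard's harmonic approximation \cite{Al}. The outcome resembles the energy identities for harmonic maps \cite{LR,NV}. Its use in a differential inequality follows \cite{W13}. The truncations go back to J\"ager and Luckhaus \cite{JL}, and De Giorgi's method was applied to chemotaxis in \cite{PV}. Section 2 recalls the local theory. Section 3 proves the functional inequalities, which do not involve time. Section 4 contains the blow-up criterion and the decay estimate, and Section 5 the convergence to the heat kernel.

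\section{Well-posedness and truncated free energies}

\subsection{Notation and preliminaries}

We set $n:=N-2$ and $\omega:=|\mathbb S^{N-1}|$, and $K(x):=|x|^{-n}/(n\omega)$ is the Newtonian kernel. We write $\rho_t=\rho(t,\cdot)$, $\sigma(A)=\int_A\sigma$ and $\log_+=\max\{\log,0\}$. The Fourier transform is the unitary one, so that $|\hat f|\le\|f\|_1$. The heat kernel is $G(t,x)=(4\pi t)^{-N/2}e^{-|x|^2/4t}$, and
\begin{equation}\label{heat}
\|\nabla^ie^{t\Delta}f\|_p\le Ct^{-\frac i2-\frac N2(\frac1q-\frac1p)}\|f\|_q\qquad(1\le q\le p\le\infty).
\end{equation}

\begin{Lemma}\label{lem:sob}
Let $0\le\sigma\in W^{1,1}\cap L^\infty$, $0\le v\in W^{1,\infty}$, and $U:=\|\sigma\|_1^{1/N}\|\nabla\sigma-\sigma\nabla v\|_1$. There is $C=C(N)$ such that, for all $h,\ell>0$,
\[
\int\sigma\log_+\sigma\le C\Big(\int\sigma v+U\Big),\qquad
\int_{\{\sigma>h\}}\sigma\le\frac1\ell\int\sigma v+Ce^{2\ell}h^{-1/N}U.
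\]
\end{Lemma}

\begin{proof}
The function $u=\sigma e^{-v}$ satisfies $|\nabla u|\le|\nabla\sigma-\sigma\nabla v|$. By H\"older's and Sobolev's inequalities, $\int u^{1+1/N}\le\|u\|_1^{1/N}\|u\|_{N/(N-1)}\le CU$. Where $\sigma\ge1$, either $\log\sigma\le2(N+1)v$ or $u^{1+1/N}\ge\sigma^{1+1/(2N)}$. Where $\sigma>h$, either $v\ge\ell$ or $u^{1+1/N}\ge e^{-2\ell}h^{1/N}\sigma$.
\end{proof}

\subsection{Local-in-time existence}

Throughout, $(\rho_0,c_0)$ is a pair of nonnegative functions in
\[
\mathcal X:=(L^1\cap L^\infty)\times(W^{1,1}\cap W^{1,\infty}),
\]
and $M:=\int\rho_0$. With $\mathcal S(t):=e^{t(\Delta-\kappa)/\tau}$, Duhamel's formulas read
\begin{equation}\label{duh}
\rho_t=e^{t\Delta}\rho_0-\int_0^t\nabla e^{(t-s)\Delta}\cdot(\rho_s\nabla c_s)\,ds,\qquad
c_t=\mathcal S(t)c_0+\frac1\tau\int_0^t\mathcal S(t-s)\rho_s\,ds.
\end{equation}
The next statement is standard. It follows from \eqref{heat} by a contraction argument for \eqref{duh} in $L^\infty((0,T);\mathcal X)$, a bootstrap and the maximum principle; compare \cite{NSU,W20}.

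\begin{Proposition}\label{pr:local}
There is a unique maximal solution of \eqref{duh}, locally bounded in $\mathcal X$ on an interval $[0,T^*)$. It is nonnegative, has mass $M$, is continuous in $L^p\times W^{1,p}$ for $p<\infty$, and is of class $C^1$ on $(0,T^*)$ with values in $W^{k,1}\cap W^{k,\infty}$ for every $k$. On compact subintervals of $[0,T^*)$ it depends continuously on the data in $\mathcal X$. If $T^*<\infty$, then $\limsup_{t\to T^*}\|\rho_t\|_\infty=\infty$.
\end{Proposition}

The pair $(\ell^2\rho(\ell^2t,\ell x),\,c(\ell^2t,\ell x))$ solves \eqref{KS} with $\ell^2\kappa$ in place of $\kappa$, and has mass $\ell^{-n}M$. In all proofs we may therefore assume that $M\le1$. Then \eqref{duh} gives
\begin{equation}\label{chat}
|\hat c_t(k)|\le\|c_0\|_1+(\kappa+|k|^2)^{-1}.
\end{equation}

\subsection{Truncated free energies}

For $\lambda,h>0$ with $\lambda+h\le1$, fix a smooth convex function $g=g_{\lambda,h}$ with $g=0$ on $[0,\lambda]$, $g'=1$ on $[\lambda+h,\infty)$ and $g''\le2/h$. We split the density by writing
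\[
\sigma:=g(\rho),\qquad\bar\rho:=\rho-\sigma,\qquad q:=\rho g'(\rho)-g(\rho),\qquad M_\lambda:=\int_{\{\rho>\lambda\}}\rho.
\]
Then $(1-g')\rho\le\bar\rho\le\min\{\rho,\lambda+h\}$ and $0\le q\le\bar\rho\,\one_{\{\rho>\lambda\}}$. Let $\Phi$ vanish on $[0,\lambda]$ and satisfy $\Phi''(\rho)=g'(\rho)/\rho$, so that
\begin{equation}\label{Phi}
(\rho\log_+\rho-\rho)_+\le\Phi(\rho)\le\rho\log_+(\rho/\lambda).
\end{equation}
For a function $v$ with the regularity of $c$, put $J_v:=\rho\nabla v-\nabla\rho$ and
\[
F[v]:=\int\Big(\Phi(\rho)-\rho v+\frac12|\nabla v|^2+\frac\kappa2v^2\Big),\qquad D[v]:=\int g'(\rho)\frac{|J_v|^2}\rho.
\]
We have $\partial_t\rho=-\nabla\cdot(J_v+\rho\nabla(c-v))$ and $\nabla(\Phi'(\rho)-v)=-g'J_v/\rho-(1-g')\nabla v$. Therefore
\begin{multline}\label{dF}
\frac d{dt}F[v]=-D[v]-\int\bar\rho\,\Delta v-\int(1-g')\rho|\nabla v|^2-\int\partial_tv\,(\Delta v-\kappa v+\rho)\\
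-\int\nabla(c-v)\cdot\big(g'J_v+(1-g')\rho\nabla v\big).
\end{multline}

\section{Bounds on the interaction energy}

In this section $0\le\sigma\in W^{1,1}\cap W^{1,\infty}$ is arbitrary, and constants depend only on $N$. We write
\begin{equation}\label{defs}
m=\int\sigma,\quad w=K*\sigma,\quad j=\nabla\sigma-\sigma\nabla w,\quad E=\int\sigma w=\|\nabla w\|_2^2,\quad S=\int\sigma\log_+\sigma.
\end{equation}

\begin{thm}\label{th:static}
There are $C>0$ and $\gamma\in(0,1)$ such that, whenever $m\le1$,
\begin{enumerate}
\item[i)] $E+S\le Cm^{1/N}(\|j\|_1+m)$;
\item[ii)] $E\le2S+C(1+\|j\|_1)^{1-\gamma}$.
\end{enumerate}
\end{thm}

\begin{Remark}
The constant $2$ in ii) is the one we need, since the free energy is essentially $S-E/2$.
\end{Remark}

\subsection{Virial identities}

Let $X$ be a Lipschitz vector field with compact support. Computing $-\int\sigma\nabla w\cdot X$ in three ways gives
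\begin{align}
\int\sigma\nabla\cdot X+\int j\cdot X
&=\int\Big(\frac12|\nabla w|^2\,\nabla\cdot X-\nabla w\cdot(\nabla X)\nabla w\Big)\label{V1}\\
&=\frac1{2\omega}\iint\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^N}\,\sigma(x)\sigma(x').\label{V2}
\end{align}
We also note that, for any ball $B$,
\begin{equation}\label{loc}
\iint_{B\times B}K(x-x')\sigma(x)\sigma(x')\le C\int_{2B}|\nabla w|^2.
\end{equation}
Indeed, let $w'=K*(\sigma\one_B)$ and let $\zeta$ be a cutoff between $B$ and $2B$. The left side is $\|\nabla w'\|_2^2$. It is at most $\int\sigma\zeta w'=\int\nabla w\cdot\nabla(\zeta w')$, and $\|\nabla(\zeta w')\|_2\le C\|\nabla w'\|_2$ by Sobolev's inequality.

For $y\in\R^N$ set $u_y(x):=(x-y)\cdot\nabla w(x)$ and
\[
a(y,r):=\frac{\sigma(B_r(y))}{\omega r^n},\qquad
b(y,r):=\frac1{\omega r^{N-1}}\int_{\partial B_r(y)}u_y^2,\qquad
e(y,r):=\frac1{2\omega r^n}\int_{B_r(y)}|\nabla w|^2.
\]
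The mean of $u_y$ on $\partial B_r(y)$ is $-a(y,r)$, so
\begin{equation}\label{wa}
b\ge a^2,\qquad w(y)=\int_0^\infty a(y,r)\dl r.
\end{equation}
With $X=(x-y)\big(\max\{|x-y|,r\}^{-n}-R^{-n}\big)_+$ and $r<R$, identity \eqref{V1} becomes
\[
(e-a)(y,R)-(e-a)(y,r)=\int_r^R(b-2a)(y,t)\dl t-\frac1{n\omega}\int j\cdot X.
\]
Writing $Y(y,r,R):=\int_{B_R(y)}|j(x)|\max\{|x-y|,r\}^{1-n}dx$, we obtain
\begin{equation}\label{mono}
e(y,r)+\int_r^Rb\,\dl t\le e(y,R)+a(y,r)+2\int_r^Ra\,\dl t+CY(y,r,R).
\end{equation}

For $P>0$ let $r_P(y):=\sup\{r>0:a(y,r)\ge P\}$, with $\sup\emptyset=0$. For all $x$ and $t$,
\begin{equation}\label{count}
\sigma\big(\{y:|x-y|\le t,\ r_P(y)\le t\}\big)\le\min\{CPt^n,m\},
\end{equation}
because this set lies within distance $2t$ of any one of its points. Summing over dyadic $t$,
\begin{equation}\label{Ybound}
\int_{\{r_P\le R\}}\sigma(y)\,Y(y,r_P(y),R)\,dy\le CP\min\{R,(m/P)^{1/n}\}\,\|j\|_1\qquad(0<R\le\infty).
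\end{equation}

\begin{Lemma}\label{lem:stop}
Let $\Aa_P:=\int\sigma(y)\int_{r_P(y)}^\infty a(y,t)\dl t\,dy+P^{1-1/n}m^{1/n}\|j\|_1$. Then
\begin{gather}
\int\sigma(y)\Big(\sup_{r>r_P(y)}e(y,r)+\int_{r_P(y)}^\infty b(y,t)\dl t\Big)dy\le C\Aa_P,\label{above}\\
\int\sigma(y)\int_0^{r_P(y)}a(y,t)\dl t\,dy\le CP^{-1}\Aa_{2^nP}.\label{below}
\end{gather}
\end{Lemma}

\begin{proof}
For \eqref{above}, let $R\to\infty$ in \eqref{mono}, and use $a(y,r)\le C\int_r^{2r}a\,dt/t$ and \eqref{Ybound}.

For \eqref{below}, Vitali's lemma gives disjoint balls $B_i$, with centers $y_i$ and radii $r_i=r_P(y_i)>0$, such that each ball $B_{r_P(y)}(y)$ lies in some $5B_i$. The left side of \eqref{below} is then at most
\[
\sum_i\iint_{5B_i\times5B_i}K\sigma\sigma\le C\sum_i\int_{10B_i}|\nabla w|^2,
\]
by \eqref{loc}. For $y\in B_i$ we have $r_{2^nP}(y)\le r_i$ and $\int_{10B_i}|\nabla w|^2\le Cr_i^n\,e(y,11r_i)$. Average the last inequality over $y\in B_i$ with respect to $\sigma$, use $\sigma(B_i)=\omega Pr_i^n$, and apply \eqref{above} with $2^nP$.
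\end{proof}

\subsection{The linear bound}

\begin{proof}[Proof of point \emph{i)} of Theorem \ref{th:static}]
By \eqref{wa} and \eqref{below}, for $P\le1$,
\[
E\le\frac CP\int\sigma(y)\int_0^\infty a\,\one_{\{a\le2^nP\}}\dl t\,dy+C(m/P)^{1/n}\|j\|_1.
\]
We add these inequalities for the $k$ values $P=2^{-k-1},\dots,2^{-2k}$. The sum of $P^{-1}a\one_{\{a\le2^nP\}}$ is geometric, so
\[
kE\le C\int_0^\infty\int\sigma\min\{1,4^ka\}\,dy\,\dl t+C_k\,m^{1/n}\|j\|_1,
\]
with $C$ independent of $k$. Since $\int a(y,t)\,dy=mt^2/N$, the inner integral is at most $\sigma(\{\sigma>1/t\})+4^kmt$. It is also at most $4^km^2t^{-n}$. We use the first bound for $t\le m^{1/N}$ and the second one otherwise, and get
\[
kE\le CS+C_k\,m^{1/N}(\|j\|_1+m).
\]
By Lemma \ref{lem:sob}, $S\le CE+Cm^{1/N}\|j\|_1$. It remains to fix $k$ large.
\end{proof}

\subsection{The mass of a filament}

The quantities $a$, $b$, $e$ and
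\[
\beta(y,t):=t^{-N}\int_{B_t(y)}u_y^2+t^{1-n}\int_{B_t(y)}|j|
\]
are invariant under the scaling $\sigma\mapsto s^2\sigma(s\,\cdot)$. The next lemma does not require $m\le1$. Its constant $4\omega$ is $8\pi$ times the volume of the unit ball of $\R^n$.

\begin{Lemma}\label{lem:filament}
There is $C_0=C_0(N)\ge2$ with the following property. Let $Q\ge C_0$ and $A=Q^{C_0}$. Let $\Gg\subset B_1$ be a measurable set containing $0$, such that every $y\in\Gg$ satisfies
\begin{equation}\label{good}
a(y,t)\le Q\quad\text{for }t\ge1/A,\qquad\beta(y,t)\le Q\quad\text{for }1/A\le t\le100.
\end{equation}
If $e(0,1)\ge A$, then $\sigma(\Gg)\le4\omega+1/Q$.
\end{Lemma}

\begin{proof}
We use two small parameters, $\eta=Q^{-C_1}$ and $h=\eta^4$. The letter $\Lambda$ denotes any quantity $Q^C$ in which $C$ depends only on $N$, and not on $C_1$ or $C_0$. At the end $C_1$ is taken large, and then $C_0$ much larger. We may assume that $\sigma(\Gg)\ge1$.

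\medskip\noindent\textbf{Step 1: the energy lies near a plane.}
By \eqref{good} and a covering, the part of $\Gg$ within distance $t\in[1/A,1]$ of an $(n-1)$-dimensional subspace has mass at most $CQt$. So there are $y_1,\dots,y_n\in\Gg$, each at distance at least $1/(CQ)$ from the linear span of the preceding ones. Choose coordinates $x=(z,\xi)\in\R^n\times\R^2$ in which they span $\{\xi=0\}$. Since $y_i\cdot\nabla w=u_0-u_{y_i}$, \eqref{good} gives
\begin{equation}\label{tilt}
\int_{B_{99}}|\nabla_zw|^2\le\Lambda.
\end{equation}
For $y=(z_y,\xi_y)$ let $Z_t(y):=\{|z-z_y|<t,\ |\xi-\xi_y|<t\}$. We claim that, for $y\in\Gg$ and $1/A\le t\le30$,
\begin{equation}\label{height}
\int_{Z_t(y)}|\xi-\xi_y|^2|\nabla w|^2\le Ct^2\Big(Qt^n+\int_{B_{3t}(y)}|\nabla_zw|^2\Big).
\end{equation}
Translate $y$ to the origin, and take $X=\chi(z)(t^2-|\xi|^2)_+(0,\xi)$ in \eqref{V1}, with $\chi$ a cutoff between $|z|=t$ and $|z|=2t$. On $\{|\xi|<t\}$ the integrand on the right is
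\[
\chi\Big((t^2-|\xi|^2)|\nabla_zw|^2-|\xi|^2|\nabla w|^2+2(\xi\cdot\nabla_\xi w)^2\Big)-(t^2-|\xi|^2)(\nabla\chi\cdot\nabla_zw)(\xi\cdot\nabla_\xi w).
\]
As $\xi\cdot\nabla_\xi w=u_y-z\cdot\nabla_zw$, the claim follows from \eqref{good}. In particular,
\begin{equation}\label{excess}
\int_{Z_{29}(0)}\big(|\nabla_zw|^2+|\xi-\xi_y|^2|\nabla w|^2\big)\le\Lambda\qquad\text{for all }y\in\Gg,\text{ including }y=0.
\end{equation}

\medskip\noindent\textbf{Step 2: most of $\Gg$ lies very near a smooth graph.}
Let $0\le\zeta(\xi)\le1$ be smooth, equal to $1$ for $|\xi|\le2$ and to $0$ for $|\xi|\ge3$. For $\phi$ supported in $\{|z|\le20\}$ define
\[
\Ll(\phi):=\int\phi(z)\zeta(\xi)|\nabla w|^2,\qquad\Hh(\phi):=\int\phi(z)\zeta(\xi)\,\xi\,|\nabla w|^2.
\]
We use \eqref{V1} with $X=\zeta\,(\Psi(z),0)$, and then with $X=\zeta\,(\xi_i\nabla\psi(z),-\psi(z)\mathbf e_i)$, where $\mathbf e_1,\mathbf e_2$ is the basis of $\R^2$. For the second field the mixed terms $\partial_{\xi_i}w\,\nabla\psi\cdot\nabla_zw$ cancel. In both cases the terms containing $\nabla\zeta$ live on $\{|\xi|\ge2\}$. So \eqref{good} and \eqref{excess} give
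\begin{equation}\label{conserv}
|\Ll(\nabla\cdot\Psi)|\le\Lambda\|\Psi\|_{C^1},\qquad|\Hh(\Delta\psi)|\le\Lambda\|\psi\|_{C^2}
\end{equation}
for $\Psi$ and $\psi$ supported in $\{|z|\le20\}$.

Let $\phi$ be a smooth radial probability density on $\R^n$ which is positive exactly on the open unit ball, and let $\phi_{p,t}(z):=t^{-n}\phi((z-p)/t)$. Put $L:=\Ll(\phi_{0,20})$. Then $L\ge A/C$, and $\int_{B_{16}}|\nabla w|^2\le CL$ by \eqref{excess}. For $|p|\le2$ define
\[
\Upsilon(p):=L^{-1}\Hh(\phi_{p,1})\in\R^2.
\]
The Cauchy--Schwarz inequality and \eqref{excess} give $\|\Upsilon\|_{C^2}\le\Lambda L^{-1/2}$.

We can write $\phi_{p,1}-\phi_{0,20}=\nabla\cdot\Psi$ with $\Psi$ as above and $\|\Psi\|_{C^1}\le C$. The function $\phi_{p,h}-\phi_{p,1}$ is radial about $p$ and has mean zero, so it equals $\Delta\psi$ with $\psi$ supported in $\{|z-p|\le1\}$ and $\|\psi\|_{C^2}\le Ch^{-n}$. Hence, by \eqref{conserv},
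\begin{equation}\label{meanvalue}
|\Ll(\phi_{p,h})-L|+|\Hh(\phi_{p,h})-L\Upsilon(p)|\le\Lambda h^{-n}.
\end{equation}

Let $\Gg'$ be the set of $y\in\Gg$ with $\int_{B_{3h}(y)}|\nabla_zw|^2\le h^{n-1}$. Any ball of radius $3h$ meets $\Gg$ in mass at most $CQh^n$. So Fubini's theorem and \eqref{tilt} give
\begin{equation}\label{exceptional}
\sigma(\Gg\setminus\Gg')\le\Lambda h.
\end{equation}
Let $y\in\Gg'$ and $p=z_y$. Using \eqref{height} and the Cauchy--Schwarz inequality on $Z_h(y)$, and \eqref{excess} where $|\xi-\xi_y|\ge h$, we find
\[
|\Hh(\phi_{p,h})-\xi_y\Ll(\phi_{p,h})|\le\int\phi_{p,h}\,\zeta\,|\xi-\xi_y|\,|\nabla w|^2\le\Lambda(hL)^{1/2}+\Lambda h^{-n-1}.
\]
For $C_0$ large we have $L\ge h^{-2n-3}$, and \eqref{meanvalue} yields
\begin{equation}\label{graph}
|\xi_y-\Upsilon(z_y)|\le\Lambda\eta^2L^{-1/2}\qquad\text{for all }y\in\Gg'.
\end{equation}

\medskip\noindent\textbf{Step 3: bounds on pairs of points.}
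For bounded functions with compact support,
\[
\Bb(f,f'):=\frac1{2\omega}\iint\frac{|\xi-\xi'|^2}{|x-x'|^N}f(x)f'(x')=\int\nabla_z(K*f)\cdot\nabla_z(K*f').
\]
This is the equality of \eqref{V1} and \eqref{V2} for $X=(0,\xi)$, after a cutoff at infinity and polarization. Thus $\Bb$ has a nonnegative kernel and is also positive semidefinite.

Let $\sigma_1=\sigma\one_{B_8}$, $\sigma_2=\sigma\one_{B_{10}}$ and $w_i=K*\sigma_i$. By \eqref{good}, $|\nabla(w-w_2)|\le CQ$ in $B_9$, and $|\nabla w_1|\le CQ|x|^{1-N}$ outside $B_9$. Splitting the integral at $\partial B_9$ and using \eqref{tilt},
\[
\Bb(\sigma_1,\sigma_1)\le\Bb(\sigma_1,\sigma_2)=\int\nabla_zw_1\cdot\nabla_zw_2\le\Lambda\,\Bb(\sigma_1,\sigma_1)^{1/2}+\Lambda.
\]
So $\Bb(\sigma_1,\sigma_1)\le\Lambda$. Moreover $\iint K\sigma_1\sigma_1\le CL$ by \eqref{loc}. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{Theta}
\int_{B_8}\sigma\Theta\le\Lambda L^{1/2},\qquad\text{where}\quad
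\Theta(x):=\int_{B_8}\frac{|\xi-\xi'|+L^{-1/2}|x-x'|}{|x-x'|^{N-1}}\,\sigma(x')\,dx'.
\end{equation}

\medskip\noindent\textbf{Step 4: a virial identity across the filament.}
Fix $|p|\le1+\eta$. Take orthonormal coordinates $(\tilde z,\tilde\xi)$ centered at $(p,\Upsilon(p))$, in which the tangent plane to the graph of $\Upsilon$ at that point is $\{\tilde\xi=0\}$. We choose the rotation continuous in $p$ and within $\Lambda L^{-1/2}$ of the identity. Then $|\tilde z-(z-p)|\le\eta^2$ on $B_8$. By \eqref{graph} and the $C^2$ bound on $\Upsilon$, there is $\delta_0=\Lambda\eta^2L^{-1/2}$ such that
\begin{equation}\label{tube}
|\tilde\xi|<\delta_0\quad\text{on }\Gg'\cap\{|z-p|\le\eta\}.
\end{equation}

Let $\chi(\tilde z)=\chi_1(\tilde z/\eta)$, where $\chi_1\ge0$ is smooth, supported in the unit ball, and $\int\chi_1^2=1$. The function $\theta:=\chi(\tilde z)\zeta(\tilde\xi)$ is supported in $\Sigma_p:=B_5\cap\{|z-p|\le2\eta\}$. Set
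\[
\mu_p(\delta):=\int_{\{|\tilde\xi|<\delta\}}\theta^2\sigma,\qquad\varkappa(\delta):=\mu_p(\delta)-8\pi\eta^n.
\]
We apply \eqref{V2} with $X=\theta^2V$, where $V:=(0,\tilde\xi)\min\{1,\delta/|\tilde\xi|\}$. This field is monotone and $|V|\le\delta$. Its divergence is $2$ for $|\tilde\xi|<\delta$ and $\delta/|\tilde\xi|$ elsewhere. With primes denoting values at $x'$,
\[
X-X'=\theta\theta'(V-V')+(\theta-\theta')(\theta V+\theta'V').
\]
Let $\tilde\Bb$ be the form $\Bb$ in the new coordinates, and $f:=\theta\sigma\one_{\{|\tilde\xi|<\delta\}}$. By monotonicity, the first term contributes at least $\tilde\Bb(f,f)$ to \eqref{V2}. The second one contributes at most
\[
C\delta\iint|\theta-\theta'|\,\theta\,\frac{|\tilde\xi-\tilde\xi'|}{|x-x'|^N}\,\sigma\sigma'\le\frac{\Lambda\delta}\eta\int_{\Sigma_p}\sigma(1+\Theta)
\]
in absolute value, where \eqref{good} controls the part $x'\notin B_8$. Therefore
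\begin{equation}\label{upper}
\tilde\Bb(f,f)\le2\mu_p(\delta)+\delta\int_\delta^\infty\frac{\varkappa(r)-\varkappa(\delta)}{r^2}\,dr+\delta\Rr(p),
\end{equation}
with $\Rr(p):=\Lambda\eta^{-1}\big(\eta^n+\int_{\Sigma_p}(|j|+\sigma+\sigma\Theta)\big)$.

For a lower bound we compare $f$ with $f_0:=8\delta^{-2}\chi(\tilde z)\one_{\{|\tilde\xi|<\delta\}}$. The function $(1+|z|^2)^{-N/2}$ on $\R^n$ has integral $\omega/(2\pi)$ and a finite first moment. So, for $|\tilde\xi|<\delta$,
\[
\frac1{2\omega}\int\frac{|\tilde\xi-\tilde\xi'|^2}{|x-x'|^N}f_0(x')\,dx'=2\chi(\tilde z)+O(\delta/\eta).
\]
Since $\tilde\Bb$ is positive semidefinite and $\int f\chi\ge\mu_p(\delta)$,
\[
\tilde\Bb(f,f)\ge2\tilde\Bb(f,f_0)-\tilde\Bb(f_0,f_0)\ge4\mu_p(\delta)-16\pi\eta^n-\delta\Rr(p).
\]
Together with \eqref{upper}, this gives for all $\delta>0$
\[
2\varkappa(\delta)\le\delta\int_\delta^\infty\frac{\varkappa(r)-\varkappa(\delta)}{r^2}\,dr+2\delta\Rr(p).
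\]
Suppose that $\varkappa(\delta_0)>0$, and let $\delta$ maximize $r^{-1/2}\varkappa(r)$ over $r\ge\delta_0$. The first term on the right is then at most $\varkappa(\delta)$, so $\varkappa(\delta)\le2\delta\Rr(p)$. It follows that $\varkappa(\delta_0)^2\le\varkappa(\delta)^2\delta_0/\delta\le C\sigma(\Sigma_p)\,\delta_0\Rr(p)$. Whatever the sign of $\varkappa(\delta_0)$, we have shown that
\begin{equation}\label{slice}
\mu_p(\delta_0)\le8\pi\eta^n+C\big(\sigma(\Sigma_p)\,\delta_0\,\Rr(p)\big)^{1/2}.
\end{equation}

Finally we integrate over $|p|\le1+\eta$. By Fubini's theorem and \eqref{Theta},
\[
\int\sigma(\Sigma_p)\,dp\le\Lambda\eta^n,\qquad\delta_0\int\Rr(p)\,dp\le\Lambda\eta^2L^{-1/2}\cdot\eta^{n-1}L^{1/2}=\Lambda\eta^{n+1}.
\]
If $y\in\Gg'$ and $|p-z_y|\le\eta$, then $\theta(y)^2\ge\chi_1((z_y-p)/\eta)^2-C\eta$. With \eqref{tube} this gives $\int\mu_p(\delta_0)\,dp\ge\eta^n(1-C\eta)\sigma(\Gg')$. So \eqref{slice} and \eqref{exceptional} yield $\sigma(\Gg)\le4\omega+\Lambda\eta^{1/2}$, which is the claim for $C_1$ large.
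\end{proof}

\subsection{The sublinear bound}

\begin{proof}[Proof of point \emph{ii)} of Theorem \ref{th:static}]
Let $\Gamma:=1+\|j\|_1$. By point i), $E+S\le C\Gamma$, so we may assume that $\Gamma$ is large. Set
\[
A:=\Gamma^{1/2},\qquad Q:=A^{1/C_0},\qquad P:=Q^{1/4}.
\]
Let $d\nu:=\sigma(y)\,dy\,ds/s$, so that $E=\int a\,d\nu$. Call $(y,s)$ \emph{good} if $A\,r_P(y)<s\le1/\Gamma$ and $\beta(y,t)\le Q$ for all $t\in[s/A,100s]$. Let $\Gg_s$ be the set of $y$ for which $(y,s)$ is good.

We first discard the other pairs. We have
\[
\int_r^\infty t^{-N}\int_{B_t(y)}u_y^2\,\dl t\le Ce(y,r)+C\int_r^\infty b(y,t)\dl t.
\]
Using \eqref{above} for this part of $\beta$, and \eqref{count} for the part containing $j$, we get
\[
\int_{\{r_P(y)<s<1\}}\beta\,d\nu\le CP\Gamma.
\]
If $\beta(y,t)>Q$, then $\beta(y,\cdot)\ge Q/C$ on $[t,2t]$. Hence the pairs with $A\,r_P(y)<s\le1/\Gamma$ which are not good have $\nu$-measure at most $CP\Gamma\log\Gamma/Q$, and $a\le P$ on them. The pairs with $s\le r_P(y)$ contribute at most $C\Gamma P^{-1/n}$ to $E$, by \eqref{below}. The remaining pairs that are not good have either $s\ge1$, or $a\le P$ and $s\in(r_P,Ar_P]\cup[1/\Gamma,1]$. They contribute at most $CP\log\Gamma$. So, for some $\gamma=\gamma(N)>0$,
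\[
\int_{\text{not good}}a\,d\nu\le C\Gamma^{1-\gamma}.
\]
Define $\tilde a(y,s):=\one_{\Gg_s}(y)\,\sigma(\Gg_s\cap B_s(y))/(\omega s^n)\le a(y,s)$. By the symmetry of the condition $|y-y'|<s$,
\begin{equation}\label{Etilde}
E\le\int\tilde a\,d\nu+2\int_{\text{not good}}a\,d\nu\le\int\tilde a\,d\nu+C\Gamma^{1-\gamma}.
\end{equation}

Now fix $y$. Let $\Mm\sigma$ be the Hardy--Littlewood maximal function, and set $r_0:=\max\{1,\Mm\sigma(y)\}^{-1/2}$ and $r_1:=\max\{r_0,r_P(y)\}$. Since $a\le s^2\Mm\sigma(y)$, the scales $s\le r_1$ contribute at most $1$ to $\int\tilde a\,ds/s$. The scales $s>1/\Gamma$ contribute nothing.

Suppose that $r_1<1/\Gamma$. Let $R$ be the largest $s\in[r_1,1/\Gamma]$ with $e(y,s)\le A$, and $R=r_1$ if there is none. For $s>R$, Lemma \ref{lem:filament}, translated and rescaled, gives $\tilde a\le4+1/Q$. If $R>r_1$, then \eqref{mono} and $b\ge a^2\ge4a-4$ give
\[
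2\int_{r_1}^Ra\,\dl s\le4\log(R/r_1)+A+P+CY(y,r_P(y),1/\Gamma).
\]
We add these bounds, note that $\log(1/r_1)\le\frac12\log_+\Mm\sigma(y)$, and integrate in $y$ using \eqref{Ybound}. The result is
\begin{equation}\label{atilde}
\int\tilde a\,d\nu\le\Big(2+\frac1Q\Big)\int\sigma\log_+\Mm\sigma+CA.
\end{equation}
On $\{\Mm\sigma>1\}$ we have $\sigma\log\Mm\sigma\le\sigma\log_+\sigma+\sigma\log\Gamma+\Mm\sigma/\Gamma$. The $L\log L$ maximal inequality \cite[Chapter I]{St} states that $\int_{\{\Mm\sigma>1\}}\Mm\sigma\le C(m+S)$, which is at most $C\Gamma$. Thus $\int\sigma\log_+\Mm\sigma\le S+C\log\Gamma$. As $S/Q\le C\Gamma/Q$, \eqref{Etilde} and \eqref{atilde} prove the claim, after decreasing $\gamma$.
\end{proof}

\section{Blow-up and algebraic decay of the solution}

We return to \eqref{KS}. The results of this section are the following two theorems.

\begin{thm}[Blow-up]\label{th:blowup}
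For each $B>0$ there is $C_*=C_*(N,\tau,\kappa,B)$ such that $T^*<\infty$ whenever $\|\rho_0\|_1+\|c_0\|_1\le B$ and
\begin{equation}\label{negative}
\int\Big(\rho_0\log_+\rho_0-\rho_0c_0+\frac12|\nabla c_0|^2+\frac\kappa2c_0^2\Big)<-C_*.
\end{equation}
\end{thm}

\begin{thm}[Decay]\label{th:decay}
If $T^*=\infty$, there is a constant $C$, depending on the solution, such that
\begin{equation}\label{decay}
\|\rho_t\|_\infty\le C(1+t)^{-N/2},\qquad\|\nabla c_t\|_\infty\le C(1+t)^{-(N-1)/2}\qquad\text{for all }t\ge0.
\end{equation}
The set of data with $T^*=\infty$ is open in the nonnegative cone of $\mathcal X$.
\end{thm}

\begin{Remark}
The data with $T^*<\infty$ are dense in that cone for the weaker norm of $L^1\times W^{1,1}$. Indeed, take $0\le\varphi\in C_c^\infty$, $\varphi\ne0$, and $\alpha>0$ with $\alpha\|\nabla\varphi\|_2^2<2\|\varphi\|_2^2$. Add $\varepsilon^{-N}\varphi(x/\varepsilon)$ to $\rho_0$ and $\alpha\varepsilon^{-n}\varphi(x/\varepsilon)$ to $c_0$. The left side of \eqref{negative} tends to $-\infty$ as $\varepsilon\to0$, and $\|\varphi\|_1$ is as small as we like.
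\end{Remark}

Below $M\le1$, and constants depend on $N$, $\tau$, $\kappa$ and an upper bound for $\|c_0\|_1$. We use the notation \eqref{defs} for the truncated density $\sigma=g(\rho)$. The following lemma adapts Theorem \ref{th:static} to a field which is not the Newtonian potential of $\sigma$.

\begin{Lemma}\label{lem:transfer}
Let $v\in H^2$, $f:=\sigma+\Delta v$ and $Z:=D[v]+\|f\|_2^2+M_\lambda$. With $C=C(N)$, and for all $R>0$,
\begin{gather}
E+S\le CM_\lambda^{1/N}Z,\qquad\|j\|_1\le CZ,\label{transfer}\\
\|\nabla v\|_2^2\le\int_{|k|<R}|k|^2|\hat v|^2\,dk+2E+2R^{-2}\|f\|_2^2.\label{gradv}
\end{gather}
\end{Lemma}

\begin{proof}
Since $\Delta(v-w)=f$, we have \eqref{gradv} and $\|\nabla^2(v-w)\|_2=\|f\|_2$. Next,
\[
j=-g'J_v+\sigma\nabla(v-w)+q\nabla(v-w)+q\nabla w.
\]
The first term has $L^1$ norm at most $(M_\lambda D[v])^{1/2}$. The second has norm $\int\nabla w\cdot\nabla|\nabla(v-w)|\le E^{1/2}\|f\|_2$. Since $q\le1$ and $\int q\le M_\lambda\le1$, the third has norm at most $C\|q\|_{2N/(N+2)}\|f\|_2\le CM_\lambda^{1/2}\|f\|_2$, and the fourth at most $m\||\nabla K|*q\|_\infty\le CM_\lambda$. So $\|j\|_1\le CZ+E^{1/2}\|f\|_2$. Theorem \ref{th:static} i) and Young's inequality give \eqref{transfer}.
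\end{proof}

\subsection{Free energy bounds}

For $\delta\le1/2$ we take $g=g_{\delta,\delta}$, and write $F_\delta:=F[c]$ and $\Dd_\delta:=D[c]+\tau\|\partial_tc\|_2^2$.

\begin{Proposition}\label{pr:energy}
With $C$ independent of $\delta$, and for $0<t<T^*$,
\begin{gather}
\frac d{dt}F_\delta\le-\frac12\Dd_\delta+C\delta,\label{dissip}\\
E+\|\nabla c\|_2^2\le C(1+\Dd_\delta),\label{gradc}\\
F_\delta\ge-C(1+\Dd_\delta)^{1-\gamma}.\label{sublinear}
\end{gather}
\end{Proposition}

\begin{proof}
Take $v=c$ in \eqref{dF}. Since $\bar\rho\le2\delta$ and $\|\bar\rho\|_2^2\le2\delta$,
\[
-\int\bar\rho\,\Delta c=\int\bar\rho\,(\rho-\tau\partial_tc-\kappa c)\le\frac\tau2\|\partial_tc\|_2^2+C\delta,
\]
which gives \eqref{dissip}.

In Lemma \ref{lem:transfer} we now have $f=\tau\partial_tc+\kappa c-\bar\rho$, so $Z\le C(1+\Dd_\delta+\kappa^2\|c\|_2^2)$. By \eqref{chat} and \eqref{gradv}, $\|\nabla c\|_2^2\le C(1+Z)$. Also by \eqref{chat}, $\kappa^2\|c\|_2^2\le C_R+\kappa^2R^{-2}\|\nabla c\|_2^2$ for every $R$. Taking $R$ large, we get $Z\le C(1+\Dd_\delta)$. This proves \eqref{gradc}, and also $\|j\|_1\le C(1+\Dd_\delta)$.

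Completing the square, and using $\|K*\bar\rho\|_\infty\le C$,
\[
\frac12\|\nabla c\|_2^2-\int\rho c\ge-\frac12\int\rho\,K*\rho\ge-\frac E2-C.
\]
By \eqref{Phi}, $\int\Phi(\rho)\ge S-1$. Hence $F_\delta\ge S-E/2-C$, and \eqref{sublinear} follows from Theorem \ref{th:static} ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:blowup}]
By \eqref{dissip} and \eqref{sublinear} there is $C_2$ such that $y=-F_\delta$ satisfies $y'\ge y^{1/(1-\gamma)}/C$ whenever $y\ge C_2$. This inequality has no global solution starting above $C_2$, so
\begin{equation}\label{Flower}
T^*=\infty\quad\Longrightarrow\quad F_\delta(t)\ge-C_2\ \text{ for all }t\ge0.
\end{equation}
For $M\le1$, \eqref{Phi} shows that $F_{1/2}(0)$ is at most $1$ plus the left side of \eqref{negative}, and the theorem follows. In general we rescale with $\ell=\max\{1,B^{1/n}\}$. If $\mathcal E$ is the left side of \eqref{negative}, its rescaled value is at most $\ell^{-n}(\mathcal E+2M\log\ell)$.
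\end{proof}

\subsection{Vanishing of the mass above any level}

\begin{Lemma}\label{lem:vanish}
Assume that $T^*=\infty$, and let $0<\lambda\le1/2$ and $T\ge1$. Then
\[
\liminf_{t\to\infty}\Big(\sup_{[t,t+T]}M_\lambda+\int_t^{t+T}\Dd_{\lambda/8}\Big)=0.
\]
\end{Lemma}

\begin{proof}
Write $\langle\phi\rangle:=\limsup_{t\to\infty}t^{-1}\int_1^t\phi$. By \eqref{dissip} and \eqref{Flower}, $\langle\Dd_\delta\rangle\le C\delta$. Since $\Dd_\delta\le\Dd_{\delta'}$ for $\delta'\le\delta/2$, in fact $\langle\Dd_\delta\rangle=0$ for every $\delta$. Then $\langle E+\|\nabla c\|_2^2\rangle\le C$ by \eqref{gradc}, uniformly in $\delta$.

Let $\delta\le\lambda/4$. We have $\int\sigma c\le E^{1/2}\|\nabla c\|_2$ and
\[
\|\nabla\sigma-\sigma\nabla c\|_1=\|-g'J_c+q\nabla c\|_1\le\Dd_\delta^{1/2}+(2\delta)^{1/2}\|\nabla c\|_2.
\]
As $\sigma\ge\rho/2$ on $\{\rho>\lambda\}$, Lemma \ref{lem:sob} with $v=c$ gives $\langle M_\lambda\rangle\le C/\ell+Ce^{2\ell}\lambda^{-1/N}\delta^{1/2}$. Letting $\delta\to0$ and then $\ell\to\infty$, we find $\langle M_\lambda\rangle=0$ for every $\lambda$.

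Now fix $\delta=\lambda/4$. Then $m=\int g(\rho)$ satisfies $M_\lambda/2\le m\le M_\delta$ and
\[
\Big|\frac{dm}{dt}\Big|=\Big|\int g''(\rho)\,(\rho\nabla c-J_c)\cdot J_c\Big|\le C_\delta\big(\Dd_{\delta/2}+\Dd_{\delta/2}^{1/2}\|\nabla c\|_2\big).
\]
So $\langle m+|dm/dt|+\Dd_{\delta/2}\rangle=0$, and the lemma follows.
\end{proof}

\subsection{A bound for $\|\rho\|_\infty$}

A small amount of mass could still be very concentrated. The next result excludes this, provided that the solution exists for one more unit of time.

\begin{Proposition}\label{pr:DG}
For each $\lambda\in(0,1/2]$ there is $\varepsilon>0$ such that, if $2\le t_0<T^*-1$ and
\[
\sup_{[t_0-1,t_0+1]}M_\lambda+\int_{t_0-1}^{t_0+1}\Dd_{\lambda/8}\le\varepsilon,
\]
then $\|\rho_{t_0}\|_\infty\le2\lambda$.
\end{Proposition}

\begin{proof}
Here constants may depend on $\lambda$. Let $\lambda\le\lambda'<\lambda'+4h\le2\lambda$, let $I=[t_1,t_2]\subset[t_0-1,t_0+1]$ have length at least $1$, and put $I_r:=[t_1+r,t_2-r]$. The letter $H$ denotes any constant of the form $Ch^{-C}$. With $\mu:=\sup_IM_{\lambda'}\le\varepsilon$, we claim that
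\begin{equation}\label{step}
\sup_{I_{3h}}M_{\lambda'+4h}\le H\mu^{1+1/(2N)}.
\end{equation}
Granting this, start from $\lambda'=\lambda$ and $I=[t_0-1,t_0+1]$, and iterate with $h=2^{-k-3}\lambda$, $k\ge0$. The levels increase to $2\lambda$, the intervals contain $[t_0-\frac12,t_0+\frac12]$, and $\mu_{k+1}\le C^{k+1}\mu_k^{1+1/(2N)}$. For small $\varepsilon$ this forces $\mu_k\to0$, which proves the proposition.

To prove \eqref{step} we may assume that $\mu>0$. We take $g=g_{\lambda',h}$.

\medskip\noindent\textbf{Step 1: splitting the field.}
Write $c=v+\bar c$, where $v(t):=\tau^{-1}\int_{t_1}^t\mathcal S(t-s)\sigma_s\,ds$. By \eqref{heat}, on $I$ we have
\begin{equation}\label{vbounds}
\|v\|_1+\|\nabla v\|_1\le C\mu,\qquad|\hat v|\le C\mu\min\{1,|k|^{-2}\},\qquad\|e^{\mu^2\Delta}\partial_tv\|_1\le C\mu\log(1/\mu).
\end{equation}
The function $\bar c$ is the sum of $\mathcal S(t-t_1)c_{t_1}$, which is controlled by \eqref{chat}, and of a Duhamel term with source $\bar\rho$, where $\|\bar\rho\|_\infty\le1$ and $\|\bar\rho\|_2\le1$. So \eqref{heat} and the energy estimate for the heat equation give
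\[
\sup_{I_h}\|\nabla\bar c\|_\infty+\int_{I_h}\|\partial_t\bar c\|_2^2\le H.
\]
Let $\Dd:=D[v]+\tau\|\partial_tv\|_2^2$. Since $J_v=J_c-\rho\nabla\bar c$, the hypothesis on $\Dd_{\lambda/8}$ implies the first of the bounds
\begin{equation}\label{apriori}
\int_{I_h}\Dd\le H,\qquad\int_I\|\nabla\bar\rho\|_2^2\le2+\int_I\|\nabla c\|_2^2\le C.
\end{equation}
The second follows by multiplying \eqref{KS1} by $\bar\rho$, integrating, and using \eqref{gradc}.

\medskip\noindent\textbf{Step 2: bounds at a fixed time.}
Apply Lemma \ref{lem:transfer}, where now $f=\tau\partial_tv+\kappa v$, with $R=\mu^{-1/N}$. By \eqref{vbounds}, the integral in \eqref{gradv} is at most $C\mu^{1+2/N}$, and $\|v\|_2^2\le C\mu^2+\|\nabla v\|_2^2$. For small $\varepsilon$ the contribution of $\kappa v$ can be absorbed, and we obtain
\begin{equation}\label{fixed}
\|v\|_{H^1}^2+E+S\le C\mu^{1/N}(\Dd+\mu),\qquad\|j\|_1\le C(\Dd+\mu).
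\end{equation}
Since $\int\Phi(\rho)\le C(S+\mu)$ and $\int\rho v\le E^{1/2}\|\nabla v\|_2+\|v\|_1$, it follows that
\begin{equation}\label{Fsmall}
|F[v]|\le C\mu^{1/N}\Dd+C\mu.
\end{equation}

\medskip\noindent\textbf{Step 3: the dissipation is small.}
In \eqref{dF} we substitute $\Delta v=\tau\partial_tv+\kappa v-\sigma$. On $I_h$ the last integral in \eqref{dF} is at most $\frac12D[v]+H\mu$ in absolute value, by \eqref{vbounds}. Hence
\[
\frac d{dt}F[v]\le-\frac12\Dd+H\mu-(1+\tau)\int\bar\rho\,\partial_tv.
\]
As $\|\bar\rho-e^{\mu^2\Delta}\bar\rho\|_2\le\mu\|\nabla\bar\rho\|_2$, \eqref{vbounds} gives
\[
\Big|\int\bar\rho\,\partial_tv\Big|\le C\mu\log(1/\mu)+\mu\|\nabla\bar\rho\|_2\|\partial_tv\|_2.
\]
Multiply the differential inequality by a cutoff in time which vanishes outside $I_r$ and equals $1$ on $I_{r+h/N}$, and integrate. By \eqref{apriori} and \eqref{Fsmall}, for $h\le r<2h$,
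\[
\int_{I_{r+h/N}}\Dd\le H\mu^{1/N}\int_{I_r}\Dd+H\mu\log(1/\mu).
\]
Applying this $N$ times and using \eqref{apriori} again, we get $\int_{I_{2h}}\Dd\le H\mu\log(1/\mu)$.

\medskip\noindent\textbf{Step 4: the next level.}
On $\{\rho>\lambda'+2h\}$ we have $\sigma>h$ and $\rho\le2\sigma/h$. So Lemma \ref{lem:sob}, applied to $\sigma$ and $w$ with $\ell=1$, and \eqref{fixed} give
\[
\int_{I_{2h}}\big(M_{\lambda'+2h}+\|\nabla v\|_2^2\big)\le H\mu^{1/N}\int_{I_{2h}}(\Dd+\mu)\le H\mu^{1+1/(2N)}.
\]
With $\tilde g:=g_{\lambda'+2h,h}$ we have $\frac h2M_{\lambda'+4h}\le\int\tilde g(\rho)\le M_{\lambda'+2h}$. Moreover, on $I_h$,
\[
\frac d{dt}\int\tilde g(\rho)=\int\tilde g''\,\nabla\rho\cdot(\rho\nabla c-\nabla\rho)\le\int\tilde g''\rho^2|\nabla c|^2\le H\big(M_{\lambda'+2h}+\|\nabla v\|_2^2\big).
\]
For $t\in I_{3h}$, integrate from $s$ to $t$ and average over $s\in[t-h,t]$. This proves \eqref{step}.
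\end{proof}

\subsection{$L^\infty$ decay}

\begin{Lemma}\label{lem:small}
There is $T_0\ge1$ such that, if $t_*\ge0$, $t_*+4T_0<T^*$ and
\begin{equation}\label{window}
\|\rho_{t_*+t}\|_\infty<(4T_0)^{-N/2}\qquad\text{for }T_0\le t\le4T_0,
\end{equation}
then $T^*=\infty$, and $\|\rho_{t_*+t}\|_\infty\le t^{-N/2}$ and $\|\nabla c_{t_*+t}\|_\infty\le Ct^{-(N-1)/2}$ for all $t\ge2T_0$.
\end{Lemma}

\begin{proof}
Suppose that $\|\rho_{t_*+t}\|_\infty\le t^{-N/2}$ for $t\in[T_0,T_1]$, with $T_1\ge4T_0$. Let $t\in[2T_0,T_1]$. In the formula \eqref{duh} for $c_{t_*+t}$ we use this bound after time $t_*+t/2$, and the $L^1$ norms of $\rho$ and $c_0$ before it. By \eqref{heat}, $\|\nabla c_{t_*+t}\|_\infty\le Ct^{-(N-1)/2}$. For $t\in[4T_0,T_1]$, Duhamel's formula started at $t_*+t/2$ then gives
\[
\|\rho_{t_*+t}\|_\infty\le\big((2\pi)^{-N/2}+Ct^{1-N/2}\big)\,t^{-N/2}\le\tfrac12\,t^{-N/2}
\]
if $T_0$ is large. We conclude by continuity and Proposition \ref{pr:local}.
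\end{proof}

\begin{proof}[Proof of Theorem \ref{th:decay}]
Rescale so that $M<1$, and choose $\lambda$ with $2\lambda<(4T_0)^{-N/2}$. Lemma \ref{lem:vanish} with $T=3T_0+2$ and Proposition \ref{pr:DG} provide $t_*\ge0$ for which \eqref{window} holds. Lemma \ref{lem:small} then gives \eqref{decay}. By continuous dependence, the solutions with nearby data also satisfy $M<1$ and \eqref{window}, so they are global too.
\end{proof}

\section{Asymptotic simplification}

\begin{thm}\label{th:heat}
Let $N\ge3$, $\tau>0$ and $\kappa\ge0$, and let $(\rho_0,c_0)\in\mathcal X$ be nonnegative. Either the solution of \eqref{KS} blows up in finite time, or, for every $p\in[1,\infty]$,
\begin{equation}\label{limit}
t^{\frac N2(1-\frac1p)}\,\|\rho_t-MG(t)\|_p\longrightarrow0\qquad\text{as }t\to\infty.
\end{equation}
In the second case, if $|x|\rho_0\in L^1$, the left side of \eqref{limit} is $O(t^{-1/2}\log t)$ for $N=3$, and $O(t^{-1/2})$ for $N\ge4$.
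\end{thm}

\begin{Remark}
The constants depend on the solution, since our proof does not bound the time $t_*$ at which diffusion takes over.
\end{Remark}

\begin{proof}
With \eqref{decay} at hand, the direct argument of \cite[Section 4]{CCS} applies. Let $\vartheta(t):=t^{-1/2}\log t$ if $N=3$, and $\vartheta(t):=t^{-1/2}$ if $N\ge4$. For $t\ge2$ we split the first integral in \eqref{duh} at $t/2$ and use \eqref{heat} and \eqref{decay}:
\begin{align*}
t^{\frac N2(1-\frac1p)}\|\rho_t-e^{t\Delta}\rho_0\|_p
&\le Ct^{-1/2}\int_0^{t/2}(1+s)^{-\frac{N-1}2}\,ds+Ct^{-\frac{N-1}2}\int_{t/2}^t(t-s)^{-1/2}\,ds\\
&\le C\vartheta(t).
\end{align*}
For the heat equation, $t^{\frac N2(1-\frac1p)}\|e^{t\Delta}\rho_0-MG(t)\|_p$ tends to zero, and it is $O(t^{-1/2})$ when $|x|\rho_0\in L^1$; see \cite{DZ}. This completes the proof.
\end{proof}

\end{document}
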